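\documentclass{amsart}
\usepackage{amssymb, hyperref}

\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{The asymptotics of list-coloring powers of graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $f_k(m)$ be the largest value of $\chi_\ell(G^k)$ among graphs with $\chi(G^k)=m$. Kosar, Petrickova, Reiniger, and Yeager showed that $f_k(m)\geq cm\log m$ for infinitely many $m$, and asked how fast $f_k(m)$ grows and whether the answer depends on $k$. The known upper bounds were $m^2$ for even $k$ and $m^3$ for odd $k$. We show that $f_k(m)\sim m\log m$ for even $k$ and $f_k(m)\sim 2m\log m$ for odd $k\geq3$. Our method also shows that bipartite graphs of maximum degree $\Delta$ are $(\log\Delta)^{O(1)}$-choosable.
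\end{abstract}

\maketitle

\section{Introduction}
A graph $G$ is \emph{$K$-choosable} if it can be properly colored from any lists of $K$ colors given to its vertices; the least such $K$ is the \emph{list-chromatic number} $\chi_\ell(G)$. Joining every two vertices of $G$ at distance at most $k$ produces the \emph{$k$th power} $G^k$. For $k\geq2$ we study
\[ f_k(m)=\max\{\chi_\ell(G^k):\chi(G^k)=m\}. \]
All graphs are finite, and logarithms are natural unless a base is shown.

Kostochka and Woodall \cite{KW} conjectured that $f_2(m)=m$. Kim and Park \cite{KP} refuted this with examples giving $f_2(m)\geq cm\log m$ for infinitely many $m$. Kim, Kwon, and Park \cite{KKP} found counterexamples for every $k$, and the main theorem of Kosar, Petrickova, Reiniger, and Yeager \cite{KPRY} extends the bound $cm\log m$ to every $k$. In the other direction, Kwon (see \cite{N}) observed that $f_2(m)<m^2$, and \cite{KPRY} gives $f_k(m)<m^2$ for even $k$ and $f_k(m)<m^3$ for odd $k$. We know of no later improvement. Noel \cite{N} asked whether $f_2(m)=o(m^2)$, and whether even $f_2(m)=O(m\log m)$; see also the recent survey \cite{VSN}. The authors of \cite{KPRY} asked for the order of magnitude of $f_k(m)$ and whether it depends on $k$. We answer these questions by determining $f_k(m)$ asymptotically.

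\begin{theorem}\label{mainthm}
Fix $k\geq2$. Let $c_k=1$ if $k$ is even and $c_k=2$ if $k$ is odd. Then
\[ f_k(m)=c_k\,m\log m+O(m\log\log m). \]
\end{theorem}

We prove the lower bound in sections \ref{sec:construction} and \ref{sec:lower}. As in \cite{KP,KPRY}, we find a complete multipartite graph inside $G^k$. For $k=2$ the graphs of Kim and Park already attain the constant $1$. For larger $k$ the parts in \cite{KPRY} have size about $\sqrt m$, which gives at most the constant $1/2$; ours have size $m^{c_k-o(1)}$.

The upper bound, proved in sections \ref{sec:upper} and \ref{sec:gauss}, comes from a result about arbitrary graphs.
\newtheorem*{restated}{Theorem \ref{general}}
\begin{restated}
Suppose $H$ has a proper coloring with $m$ classes in which no vertex has more than $d$ neighbors in any one class. If $\Lambda=\log(md)$ is sufficiently large, then
\[ \chi_\ell(H)\leq\ceil{m(\log d+80\log\Lambda)+\Lambda^{150}}. \]
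\end{restated}

Alon and Krivelevich \cite{AK} conjectured that bipartite graphs of maximum degree $\Delta$ are $O(\log\Delta)$-choosable. Yu and Yu \cite{YY} recently disproved this, so the term $\Lambda^{150}$ cannot simply be dropped. The best upper bound we know of for bipartite graphs is $(4/5-\varepsilon)\Delta/\log\Delta$, due to Bradshaw, Mohar, and Stacho \cite{BMS}. Corollary \ref{polylog} lowers it to a power of $\log\Delta$.

\section{Construction}\label{sec:construction}

Fix $k\geq2$ and let $m$ be large. Let $t=\ceil{\log_2m}$, let $q$ be a prime between $m/\log^2m$ and $2m/\log^2m$, and put
\[ n=m-kt(q+1)=m-O(m/\log m). \]
Choose a set $U$ of $n$ binary words of length $t$. We will take a set $\cP$ of $q^{c_k}$ \emph{points}. The \emph{main vertices} of our graph $G$ are the pairs $(u,p)\in U\times\cP$; we call $u$ the \emph{word} and $p$ the \emph{point} of such a vertex. No two main vertices are adjacent in $G$. We connect them through one structure for each bit position $i\in[t]$.

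Suppose $k$ is even. Let $\cP=\mathbb{Z}_q$. For each $i\in[t]$ and each ordered pair $p,p'\in\cP$, possibly equal, add a path with vertices $(i,p,p',j)$ for $1\leq j\leq k-1$. Call this path a \emph{link}. Join its first vertex to every $(u,p)$ with $u_i=0$, and its last vertex to every $(u,p')$ with $u_i=1$. These main vertices are the \emph{left ends} and the \emph{right ends} of the link, respectively.

Suppose $k=2r+1$. Let $\cP$ be the point set of the affine plane of order $q$. Each line has $q$ points, each point is on $q+1$ lines, and any two points lie on a common line. For each $i\in[t]$, each $b\in\{0,1\}$, each line $\ell$, and each $p\in\ell$, add a path with vertices $(i,b,p,\ell,j)$ for $1\leq j\leq r$. Call this path a \emph{strand}, and join its first vertex to every $(u,p)$ with $u_i=b$. Finally, join $(i,0,p,\ell,r)$ to $(i,1,p',\ell,r)$ for all $i$, $\ell$, and $p,p'\in\ell$; these are the \emph{cross edges}. The vertex $(i,b,p,\ell,j)$ has \emph{level} $j$, and main vertices have level $0$. Every edge other than a cross edge changes the level by one and preserves the point.

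\section{Proof of the lower bound}\label{sec:lower}

Write $K_{n*s}$ for the complete $n$-partite graph with parts of size $s$.

\begin{lemma}\label{contains}
$G^k$ contains $K_{n*s}$ with $s=q^{c_k}$.
\end{lemma}

\begin{proof}
We show that main vertices $(u,p)$ and $(u',p')$ with $u\neq u'$ are within distance $k$. By symmetry, assume $u_i=0$ and $u'_i=1$. If $k$ is even, they are the ends of a path of length $k$ through the link for $(i,p,p')$. If $k$ is odd, take a line $\ell$ containing $p$ and $p'$. Going up the strand for $(i,0,p,\ell)$, along a cross edge, and down the strand for $(i,1,p',\ell)$ takes $2r+1$ steps.
\end{proof}

\begin{lemma}\label{colorable}
$\chi(G^k)\leq m$.
\end{lemma}

\begin{proof}
Color each main vertex by its word. We use at most $kt(q+1)$ further colors on the other vertices.

Suppose $k$ is even. Cut a path between main vertices at each main vertex it contains. Each piece either joins two main vertices with the same point or runs from a left end to a right end of a link. In the latter case it has length $k$ and its ends have different words. Hence main vertices with different points are at distance at least $k$, and at distance more than $k$ if they have the same word.

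Give $(i,p,p',j)$ the color $(i,j,p+p')$. Two distinct vertices of this color lie on links for $(i,p,p')$ and $(i,z,z')$ with $p\neq z$ and $p'\neq z'$. Consider a path between them, and let $x$ and $y$ be its first and last main vertices. If $x$ and $y$ are both left ends or both right ends of the respective links, then they have different points, so the path has length more than $k$. Otherwise the portions before $x$ and after $y$ have total length $j+(k-j)$. Also $x\neq y$, since their words differ in position $i$. Again the length is more than $k$.

Now suppose $k=2r+1$. A path from $(u,p)$ to $(u,p')$ with $p\neq p'$ uses a cross edge. If it has length at most $2r+1$, then it goes straight up one strand, crosses, and comes straight down another. This requires both $u_i=0$ and $u_i=1$ for some $i$, which is impossible.

By K\"onig's theorem, the point-line incidence graph has a proper edge-coloring $\pi$ with $q+1$ colors. Give $(i,b,p,\ell,j)$ the color $(i,b,j,\pi(p\ell))$. Two distinct vertices of this color have different points and different lines. A path between them must use a cross edge to change the point, and must visit a main vertex to change the line. It starts and ends at level $j$ and visits levels $0$ and $r$, so it has at least $2r$ edges that are not cross edges. If its length is at most $2r+1$, then it has exactly one cross edge and exactly one main vertex $x$. On each side of $x$ the coordinate $i$ is constant, while $b$ changes only at the cross edge. Thus the two neighbors of $x$ on the path have the same $i$ and different $b$. No main vertex has two such neighbors.
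\end{proof}

The next lemma is Alon's argument \cite{A}, with attention to the constant (compare Gazit and Krivelevich \cite{GK}).

\begin{lemma}\label{multipartite}
If $n$ is large and $\sqrt n\leq s\leq n^2$, then $\chi_\ell(K_{n*s})\geq n(\log s-4\log\log n)$.
\end{lemma}

\begin{proof}
Let $h=\ceil{\log^2n}$ and $K=\floor{n(\log s-4\log\log n)}$. A uniformly random $K$-subset of $[nh]$ misses a fixed $h$-subset with probability at least
\[ \left(1-\frac{K}{(n-1)h}\right)^h=\exp\left(-\frac Kn-O(1)\right)=\Omega\left(\frac{\log^4n}{s}\right). \]
Choose $s$ such $K$-subsets independently. A fixed $h$-subset meets all of them with probability $\exp(-\Omega(\log^4n))$, and there are only $\exp(O(\log^3n))$ subsets of size $h$. So for some choice, no $h$ colors meet all $s$ sets. Use these sets as the lists in every part. A proper coloring from the lists would use more than $h$ colors on each part, and hence more than $nh$ colors in all.
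\end{proof}

\begin{theorem}\label{lowerthm}
For each fixed $k\geq2$, we have $f_k(m)\geq c_k\,m\log m-O(m\log\log m)$.
\end{theorem}

\begin{proof}
Add to $G$ a disjoint copy of $K_m$. By Lemma \ref{colorable}, the $k$th power now has chromatic number exactly $m$. By Lemmas \ref{contains} and \ref{multipartite}, its list-chromatic number is at least $n(c_k\log q-4\log\log n)$. Substitute $n=m-O(m/\log m)$ and $\log q=\log m-O(\log\log m)$.
\end{proof}

\section{Upper bound}\label{sec:upper}

The following theorem completes the proof of Theorem \ref{mainthm}.

\begin{theorem}\label{upperthm}
For all $k\geq2$, we have $f_k(m)\leq c_k\,m\log m+O(m\log\log m)$, where the implied constant does not depend on $k$.
\end{theorem}

We deduce it from the general bound stated in the introduction.

\begin{theorem}\label{general}
Suppose $H$ has a proper coloring with $m$ classes in which no vertex has more than $d$ neighbors in any one class. If $\Lambda=\log(md)$ is sufficiently large, then
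\[ \chi_\ell(H)\leq\ceil{m(\log d+80\log\Lambda)+\Lambda^{150}}. \]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{upperthm}]
As in \cite{KPRY}, we cover a large ball by small ones. Fix a proper $m$-coloring of $G^k$, let $r=\floor{k/2}\geq1$, and let $B(v,j)$ be the ball of radius $j$ about $v$ in $G$. Every ball of radius $r$ is a clique of $G^k$, so it has at most $m$ vertices and at most one in each class. The ball $B(v,k)$ is covered by the balls $B(y,r)$ with $y\in B(v,k-r)$. If $k$ is even, there are at most $m$ such $y$. If $k$ is odd, there are at most $m^2$, since $B(v,r+1)$ is covered by the balls $B(x,r)$ with $x\in B(v,1)$. Thus Theorem \ref{general} applies to $G^k$ with $d=m^{c_k}$.
\end{proof}

To prove Theorem \ref{general} we would like to divide the colors at random among the classes, as Alon \cite{A} does for complete multipartite graphs. The graph may be too large for a union bound, and the Lov\'asz Local Lemma does not apply because one color can occur in arbitrarily many lists. Instead we give each vertex its own copy of the random choices, in such a way that neighboring copies nearly agree. The next lemma, proved in section \ref{sec:gauss}, makes this possible. From now on $w$ denotes an integer larger than a suitable absolute constant.

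\begin{lemma}\label{gauss}
Let $H$ be a graph with maximum degree at most $e^w$. For each vertex $v$, let $I_v$ be a nonempty set of size at most $e^w$, and let $B_v\subseteq\R^{I_v}$ be a Borel set of standard Gaussian measure at most $\exp(-w^{13})$. Then there are points $\xi_v\in\R^{I_v}\setminus B_v$ and sets $X_v\subseteq I_v$ of size at most $w^{33}$ such that
\[ |\xi_{u,i}-\xi_{v,i}|\leq1/w\qquad\text{whenever $uv\in E(H)$ and $i\in(I_u\cap I_v)\setminus(X_u\cup X_v)$.} \]
\end{lemma}

We use it in a discrete form. Let $1\leq b\leq w/2$, and let $\Omega=\{+,-\}^b$. A \emph{labeling} of a set $C$ of colors either gives each color a label in $\Omega$ or leaves it \emph{blank}. A vector $x\in\R^{C\times[b]}$ defines a labeling: the color $c$ is blank if $|x_{c,j}|\leq1/w$ for some $j$, and otherwise its label is the sequence of signs of $x_{c,1},\dotsc,x_{c,b}$. A \emph{random labeling} is one defined by a standard Gaussian vector. In a random labeling the colors are independent. Each is blank with probability at most $b/w$ and otherwise has a uniformly distributed label.

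\begin{lemma}\label{labels}
Let $H$ have maximum degree at most $e^w$. For each vertex $v$, let $C_v$ be a nonempty set of colors with $b|C_v|\leq e^w$, and declare some labelings of $C_v$ to be \emph{bad}. Suppose that for every $v$ and every $X\subseteq C_v$ with $|X|\leq w^{33}$, blanking $X$ in a random labeling gives a bad labeling with probability at most $\exp(-w^{35})$. Then there are labelings $\sigma_v$ of $C_v$, none of them bad, such that $\sigma_u(c)=\sigma_v(c)$ whenever $uv\in E(H)$ and both $\sigma_u$ and $\sigma_v$ give $c$ a label.
\end{lemma}

\begin{proof}
Let $I_v=C_v\times[b]$. Let $B_v$ consist of the vectors whose labeling can be made bad by blanking at most $w^{33}$ colors. Its measure is at most $(e^w+1)^{w^{33}}\exp(-w^{35})\leq\exp(-w^{13})$, so Lemma \ref{gauss} applies. Obtain $\sigma_v$ from the labeling defined by $\xi_v$ by blanking each color that has a coordinate in $X_v$. Then $\sigma_v$ is not bad. Labels agree across edges because two numbers of absolute value more than $1/w$ that differ by at most $1/w$ have the same sign.
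\end{proof}

Our first application is a rough bound, which will finish the coloring in the proof of Theorem \ref{general}.

\begin{lemma}\label{few}
Let $H$ have maximum degree at most $e^w$, and let $g$ be a positive integer. Suppose $H$ has a proper coloring with $m\leq e^{w/10}$ classes in which the neighbors of each vertex lie in at most $g$ classes. Then $\chi_\ell(H)\leq gw^{36}$.
\end{lemma}

\begin{proof}
We may assume $g\leq m$. Take lists $L(v)$ of size $gw^{36}$. Let $F$ be a field of order $2^\beta$ with $4m\leq2^\beta<8m$, and identify the classes with distinct elements of $F$. Choose a subset $Y\subseteq F$ whose density $p$ satisfies $1/(4g)\leq p\leq1/(2g)$. Let $b=2\beta\leq w/2$, and identify $\Omega$ with $F^2$. Say that the label $(x,y)$ \emph{activates} the class $i$ if $xi+y\in Y$. A uniform label activates each class with probability $p$, and these events are pairwise independent.

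Call a color \emph{safe} for $v$ if it has a label that activates the class of $v$ and does not activate the class of any neighbor of $v$. In a random labeling this has probability at least $\frac12(p-gp^2)\geq1/(16g)$. Let $C_v=L(v)$, and call a labeling bad if no color is safe for $v$. After any fixed $w^{33}$ colors are blanked, the probability of a bad labeling is at most $\exp(-(w^{36}-w^{33})/16)\leq\exp(-w^{35})$.

Apply Lemma \ref{labels}, and give each $v$ a color that is safe for $v$ under $\sigma_v$. If adjacent vertices $u$ and $v$ received the same color $c$, then the label $\sigma_v(c)=\sigma_u(c)$ would activate the class of $u$, so $c$ would not be safe for $v$.
\end{proof}

Taking $g=m=\chi(H)$ and $w=O(\log\Delta)$ gives the following.

\begin{corollary}\label{polylog}
Every graph $H$ with maximum degree $\Delta\geq2$ satisfies $\chi_\ell(H)=O(\chi(H)\log^{36}\Delta)$.
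\end{corollary}

\begin{proof}[Proof of Theorem \ref{general}]
Let $K$ be the claimed bound, and take lists $L(v)$ of size $K$. Number the classes $1,\dotsc,m$, and let $\phi(v)$ be the class of $v$. Put $w=\ceil{\Lambda^2}$, and choose $b$ with $m\Lambda\leq2^b<2m\Lambda$, so that $b\leq2\Lambda$. Partition $\Omega$ into sets $\Omega_1,\dotsc,\Omega_m$ of size $\floor{(1-1/\Lambda)2^b/m}$ and a remainder $\Omega_0$. Given a labeling, call a color \emph{spare} if its label is in $\Omega_0$. Say that a vertex $u$ is \emph{missed} if no color of $L(u)$ has its label in $\Omega_{\phi(u)}$.

In a random labeling, a color is spare with probability at least $1/(2\Lambda)$. For each $i\geq1$, its label lies in $\Omega_i$ with the same probability $p\geq(1-4/\Lambda)/m$. Since $\log d\leq\Lambda$, we have $pK\geq\log d+79\log\Lambda$.

Put $j=\ceil{m\Lambda^{-78}}+w^{36}$ and $g=2j$. Let $C_v$ be the union of the lists of $v$ and its neighbors. Call a labeling of $C_v$ bad if the missed neighbors of $v$ lie in more than $g$ classes, or if $L(v)$ has fewer than $gw^{36}$ spare colors.

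We bound the probability of each failure. Take $j$ neighbors of $v$ from distinct classes, and let $n_c$ be the number of their lists that contain $c$. In a random labeling, all $j$ of them are missed with probability $\prod_c(1-pn_c)\leq e^{-pKj}$. Hence the probability that at least $j$ classes contain a missed neighbor of $v$ is at most
\[ \binom mj\left(de^{-pK}\right)^j\leq\left(\frac{em\Lambda^{-79}}{j}\right)^j\leq e^{-j}. \]
By the Chernoff bound, $L(v)$ has fewer than $K/(4\Lambda)$ spare colors with probability at most $\exp(-K/(16\Lambda))$. Moreover $K/(4\Lambda)\geq gw^{36}+w^{33}$, because the right side is $O(m\Lambda^{-6}+\Lambda^{144})$. Blanking one color creates missed vertices in at most one class and removes at most one spare color. So after at most $w^{33}$ fixed colors are blanked, the labeling is bad with probability at most
\[ e^{-j}+\exp(-K/(16\Lambda))\leq\exp(-w^{35}). \]

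Both $\Delta(H^3)\leq(md+1)^3$ and $b|C_v|\leq b(md+1)K$ are at most $e^w$. We may therefore apply Lemma \ref{labels} to the graph $H^3$. The resulting labelings $\sigma_v$ never give different labels to a color at vertices within distance $3$ in $H$.

Call $u$ \emph{served} if there are a color $c\in L(u)$ and a vertex $x$, equal or adjacent to $u$, with $\sigma_x(c)\in\Omega_{\phi(u)}$. Give $u$ such a color $c$, and call $x$ its \emph{witness}. Adjacent served vertices lie in different classes and have witnesses within distance $3$, so they receive different colors.

Let $H'$ be the subgraph induced by the remaining vertices, and let $v\in V(H')$. Every neighbor of $v$ in $H'$ is missed under $\sigma_v$, so these neighbors lie in at most $g$ classes. The list $L(v)$ has at least $gw^{36}$ colors that are spare under $\sigma_v$. No served neighbor of $v$ uses one of them, since its witness is within distance $2$ of $v$. By Lemma \ref{few}, we can color $H'$ from these spare colors.
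\end{proof}

\section{Proof of Lemma \ref{gauss}}\label{sec:gauss}

We penalize each vertex for being near its bad set and each edge for a disagreement between its ends. The penalties are the entries of a matrix, and we minimize its largest eigenvalue, which bounds all of them at once. We then test the minimizer against a contraction toward the origin and against random perturbations built from the leading eigenvectors. Averaging over variations in this way is familiar from the instability of harmonic maps into spheres \cite{Le}. Discarding a few directions by a dimension count is an idea from discrepancy theory \cite{BF,LM}.

In this section $o(1)$ denotes a quantity that tends to $0$ as $w\to\infty$, uniformly in all other data. We write $z_+=\max\{z,0\}$. Let $Z$ be a standard Gaussian vector in $\R^I$. The Ornstein--Uhlenbeck semigroup and its generator are
\[ P_tF(x)=\E F\bigl(e^{-t}x+\sqrt{1-e^{-2t}}\,Z\bigr),\qquad \cL F=\tr\nabla^2F-\langle x,\nabla F\rangle. \]
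If $F$ is a Borel function of at most exponential growth, then $P_tF$ is smooth for $t>0$ and $\partial_tP_tF=\cL P_tF$. We first construct the vertex penalty.

\begin{lemma}\label{potential}
Let $1\leq|I|\leq e^w$, and let $B\subseteq\R^I$ be a Borel set of standard Gaussian measure at most $\exp(-w^{13})$. There is a smooth function $W\colon\R^I\to[1,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] $W(0)\leq\exp(w^2)$.
\item[(b)] Every eigenvalue of $\nabla^2W(x)$ is at least $-w^{-5}W(x)$.
\item[(c)] If $W(x)\leq\exp(w^2+1)$, then $\sum_i(|x_i|-2w)_+\leq3w^{12}$, and at $x$ we have
\[ \cL W+(w^{10}-1)\frac{|\nabla W|^2}{W}\leq2-W. \]
\item[(d)] If $W(x)\leq e^{3w}$, then there is $\xi\notin B$ such that $|\xi_i-x_i|\leq3w^{-3/2}$ for every $i$ with $|x_i|\leq3w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t_0=w^{-5}$ and $\rho=w^{10}$, and define
\begin{gather*}
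\Gamma(x)=\exp\Bigl(\sum_i(|x_i|-w)_+\Bigr),\qquad \Phi=\Gamma+\exp(w^{12})\mathbf{1}_B,\\
h=1+\int_{t_0}^we^{-\rho(w-t)}P_t\Phi\,dt,\qquad W=h^{1/\rho}.
\end{gather*}
We have $\E\Gamma(Z)^2\leq(1+2e^2e^{-2w})^{|I|}=1+o(1)$, and so $\E\Phi(Z)^2\leq4$. Note also that
\begin{equation}\label{hlower}
h(x)\geq\exp(-w^{11})\int_{t_0}^{2t_0}P_t\Phi(x)\,dt.
\end{equation}

For (a), we have $P_t\Gamma(0)\leq\E\Gamma(Z)\leq2$. Thus $h(0)\leq1+(2+\exp(w^{12}))/\rho\leq\exp(w^{12})$.

For (b), note that $P_t\Phi(x)$ is a nonnegative mixture of the functions
\[ x\mapsto\exp\left(-\frac{|y-e^{-t}x|^2}{2(1-e^{-2t})}\right),\qquad y\in\R^I. \]
When $t\geq t_0$, each of these becomes log-convex on multiplication by $\exp(|x|^2/(2t_0))$. Sums and integrals of log-convex functions are log-convex, so $h(x)\exp(|x|^2/(2t_0))$ is log-convex. Therefore, as quadratic forms,
\[ \nabla^2W\geq W\,\nabla^2\log W\geq-\frac{W}{\rho t_0}=-w^{-5}W. \]

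For (c), suppose $\log h(x)\leq w^{12}+w^{10}$. Since $\Gamma$ is convex, Jensen's inequality gives $P_t\Gamma(x)\geq\Gamma(e^{-t}x)\geq\Gamma(x/2)$ for $t\leq2t_0$. By \eqref{hlower},
\[ \sum_i(|x_i|-2w)_+=2\log\Gamma(x/2)\leq2\left(\log h(x)+w^{11}+5\log w\right)\leq3w^{12}. \]
In particular $|x|^2\leq16w^{24}e^w$. The law of $e^{-w}x+\sqrt{1-e^{-2w}}\,Z$ has a density with respect to standard Gaussian measure, and the square of this density has integral
\[ (1-e^{-4w})^{-|I|/2}\exp\left(\frac{|x|^2}{e^{2w}+1}\right)=1+o(1). \]
So $P_w\Phi(x)\leq3$ by the Cauchy--Schwarz inequality. Integrating by parts in $t$, we find that at $x$,
\[ \cL h=P_w\Phi-e^{-\rho(w-t_0)}P_{t_0}\Phi-\rho(h-1)\leq3+\rho-\rho h. \]
The chain rule and the inequality $W\leq h$ now give
\[ \cL W+(\rho-1)\frac{|\nabla W|^2}{W}=\frac{W}{\rho h}\,\cL h\leq2-W. \]

For (d), we have $h(x)\leq\exp(3w^{11})$. By \eqref{hlower}, some $t\in[t_0,2t_0]$ satisfies
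\[ P_t\mathbf{1}_B(x)\leq w^5\exp(4w^{11}-w^{12})<1/2. \]
The probability that some $|Z_i|$ exceeds $w$ is at most $2\exp(w-w^2/2)<1/2$. Hence there is a vector $z$ with all $|z_i|\leq w$ such that $\xi=e^{-t}x+\sqrt{1-e^{-2t}}\,z$ is not in $B$. If $|x_i|\leq3w$, then $|\xi_i-x_i|\leq3wt+w\sqrt{2t}\leq3w^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gauss}]
We may assume $H$ is connected. Let $W_v$ be the function that Lemma \ref{potential} provides for $B_v$, and put
\[ \tau=w^3,\qquad\delta=w^{-9},\qquad s=w^{16}. \]

\emph{The matrix.} A \emph{state} consists of vectors $\theta_v\in\R^{I_v}$ and $a_v\in[0,\infty)^{I_v}$ for each vertex $v$, subject to $\sum_ia_{v,i}\leq s^2$. For $uv\in E(H)$ and $i\in I_u\cap I_v$, let
\[ y^i_{uv}=\tau(\theta_{u,i}-\theta_{v,i}),\qquad A^i_{uv}=e^{-a_{u,i}-a_{v,i}}\cosh y^i_{uv}. \]
Sums involving these quantities run over the indices for which they are defined, and pairs $u,v$ are always ordered. Define a symmetric matrix $A$, indexed by $V(H)$, by
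\[ A_{uu}=W_u(\theta_u),\qquad A_{uv}=1+\sum_iA^i_{uv}\quad\text{for }uv\in E(H), \]
with all other entries $0$. Let $\lambda=\lambda_1\geq\lambda_2\geq\dotsb$ be its eigenvalues, with orthonormal eigenvectors $\psi=\psi_1,\psi_2,\dotsc$. By the Perron--Frobenius theorem, $\lambda$ is simple, we may take $\psi$ positive, and every entry of $A$ is at most $\lambda$. Being simple, $\lambda$ is a smooth function of the state. If the state moves along a line and primes denote derivatives, the standard perturbation formulas are
\begin{equation}\label{perturb}
\lambda'=\langle\psi,A'\psi\rangle,\qquad
\lambda''=\langle\psi,A''\psi\rangle+2\sum_{j\geq2}\frac{\langle\psi_j,A'\psi\rangle^2}{\lambda-\lambda_j}.
\end{equation}

In the all-zero state, property (a) shows that every row sum of $A$ is at most $\exp(w^2+1)$. By (c), the states with $\lambda\leq\exp(w^2+1)$ form a compact set. So some state minimizes $\lambda$. Fix such a state; then (c) applies at every $\theta_u$. We will show that $\lambda\leq e^{3w}$.

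Write $\mu_{uv}=A_{uv}\psi(u)\psi(v)/\lambda$ and $\mu^i_{uv}=A^i_{uv}\psi(u)\psi(v)/\lambda$. These are symmetric in $u$ and $v$, and they satisfy $\sum_i\mu^i_{uv}\leq\mu_{uv}$ and $\sum_v\mu_{uv}=\psi(u)^2$.

\emph{No coordinate dominates.} We claim that
\begin{equation}\label{spread}
\sum_v\mu^i_{uv}\leq\psi(u)^2/s\qquad\text{for all $u$ and all $i\in I_u$.}
\end{equation}
Fix $u$, and let $\nu_i$ be the left side. By \eqref{perturb}, $\partial\lambda/\partial a_{u,i}=-2\lambda\nu_i$. Suppose $\max_i\nu_i>\psi(u)^2/s$. Minimality forces $\sum_ia_{u,i}=s^2$, and it forces $\nu_i$ to be maximum whenever $a_{u,i}>0$. Since $\sum_i\nu_i\leq\psi(u)^2$, there are fewer than $s$ such indices, so one of them has $a_{u,i}\geq s$. By (c), all coordinates of all $\theta_v$ have absolute value at most $4w^{12}$. For this $i$ we therefore have $A^i_{uv}\leq\exp(8w^{15}-s)\leq1/s\leq A_{uv}/s$. Summing over $v$ gives $\nu_i\leq\psi(u)^2/s$, a contradiction.

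\emph{The leading eigenvectors.} Let $N\geq1$ be the number of indices $j$ with $\lambda_j\geq(1-\delta)\lambda$. Define
\[ x_u=\left(\frac{\psi_1(u)}{\psi(u)},\dotsc,\frac{\psi_N(u)}{\psi(u)}\right)\in\R^N,\qquad\kappa_u=|x_u|^2,\qquad\kappa_{uv}=\min\{\kappa_u,\kappa_v\}. \]
By orthonormality, $\sum_u\psi(u)^2x_ux_u^{\mathsf T}$ is the identity matrix, so $\sum_u\psi(u)^2\kappa_u=N$. Also $\sum_{u,v}\mu_{uv}\langle x_u,x_v\rangle=\sum_{j\leq N}\lambda_j/\lambda\geq(1-\delta)N$. Hence
\begin{equation}\label{energy}
\sum_{u,v}\mu_{uv}|x_u-x_v|^2\leq2\delta N,\qquad
\sum_{u,v}\mu_{uv}(\kappa_u-\kappa_{uv})\leq3\sqrt\delta\,N.
\end{equation}
The second bound follows from the first by the Cauchy--Schwarz inequality, using $|\kappa_u-\kappa_v|\leq|x_u-x_v|\,|x_u+x_v|$.

If each $\theta_u$ moves with velocity $\eta_u$ while the $a_u$ stay fixed, then for $uv\in E(H)$,
\begin{align*}
A'_{uu}&=\langle\nabla W_u,\eta_u\rangle, & A'_{uv}&=\tau\sum_iA^i_{uv}\tanh(y^i_{uv})(\eta_{u,i}-\eta_{v,i}),\\
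A''_{uu}&=\langle\eta_u,\nabla^2W_u\,\eta_u\rangle, & A''_{uv}&=\tau^2\sum_iA^i_{uv}(\eta_{u,i}-\eta_{v,i})^2.
\end{align*}
Here and below, $W_u$ and its derivatives are evaluated at $\theta_u$. Minimality gives $\lambda'=0$ and $\lambda''\geq0$ for every $\eta$.

\emph{The second variation.} Let $\zeta$ consist of a vector $\zeta_i\in\R^N$ for each $i\in\bigcup_vI_v$, and take $\eta_{u,i}=\langle x_u,\zeta_i\rangle$. Consider the quadratic form
\[ Q(\zeta)=\langle\psi,A''\psi\rangle+\frac{2}{\delta\lambda}|A'\psi|^2. \]
The conditions $\langle\psi_j,A'\psi\rangle=0$ for $j\leq N$ define a subspace of codimension at most $N$. On this subspace \eqref{perturb} gives $Q(\zeta)\geq\lambda''\geq0$. For arbitrary $\zeta$, the off-diagonal entries of $A''$ are nonnegative, so (b) and $W_u\leq\lambda$ give
\[ Q(\zeta)\geq-w^{-5}\lambda\sum_u\psi(u)^2|\eta_u|^2\geq-w^{-5}\lambda|\zeta|^2. \]
Extending an orthonormal basis of the subspace to the whole space, we obtain $\tr Q\geq-w^{-5}\lambda N$.

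On the other hand, $\tr Q=\E Q(\zeta)$ when $\zeta$ is standard Gaussian. By \eqref{energy},
\[ \E\langle\psi,A''\psi\rangle\leq\sum_u\psi(u)^2\kappa_u\tr\nabla^2W_u+2\tau^2\delta\lambda N. \]
The entry of $A'\psi$ at $u$ is
\[ \psi(u)\langle\nabla W_u,\eta_u\rangle+\frac{\tau\lambda}{\psi(u)}\sum_i\Bigl\langle\sum_v\mu^i_{uv}\tanh(y^i_{uv})(x_u-x_v),\ \zeta_i\Bigr\rangle. \]
The first term has variance $\psi(u)^2\kappa_u|\nabla W_u|^2$. By the Cauchy--Schwarz inequality and \eqref{spread}, the second has variance at most
\[ \frac{\tau^2\lambda^2}{\psi(u)^2}\sum_i\Bigl(\sum_v\mu^i_{uv}\Bigr)\Bigl(\sum_v\mu^i_{uv}|x_u-x_v|^2\Bigr)\leq\frac{\tau^2\lambda^2}{s}\sum_v\mu_{uv}|x_u-x_v|^2. \]
Therefore
\[ \E|A'\psi|^2\leq2\sum_u\psi(u)^2\kappa_u|\nabla W_u|^2+4\tau^2\lambda^2\delta N/s. \]
Since $\tau^2\delta$ and $\tau^2/s$ are $o(1)$, comparing the two bounds on $\tr Q$ yields
\begin{equation}\label{second}
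\sum_u\psi(u)^2\kappa_u\Bigl(\tr\nabla^2W_u+\frac4{\delta\lambda}|\nabla W_u|^2\Bigr)\geq-o(1)\lambda N.
\end{equation}

\emph{The first variation.} Now take $\eta_u=\kappa_u\theta_u$. The equation $\lambda'=0$ reads
\[ -\sum_u\psi(u)^2\kappa_u\langle\theta_u,\nabla W_u\rangle=\tau\lambda\sum_{u,v,i}\mu^i_{uv}\tanh(y^i_{uv})(\kappa_u\theta_{u,i}-\kappa_v\theta_{v,i}). \]
Replace the last factor by $\kappa_{uv}(\theta_{u,i}-\theta_{v,i})$. By symmetry, the right side changes by at most
\[ 2\tau\lambda\sum_{u,v,i}\mu^i_{uv}(\kappa_u-\kappa_{uv})|\theta_{u,i}|\leq2\tau\lambda\Bigl(6w\sqrt\delta+\frac{3w^{12}}{s}\Bigr)N=o(1)\lambda N. \]
To see the inequality, write $|\theta_{u,i}|\leq2w+(|\theta_{u,i}|-2w)_+$. Use \eqref{energy} for the first part, and use \eqref{spread} and (c) for the second. Next, $y\sinh y\geq\cosh y-1$ for all real $y$, so every edge $uv$ satisfies
\[ \sum_iA^i_{uv}\,y^i_{uv}\tanh y^i_{uv}\geq A_{uv}-1-e^w. \]
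Also $2\psi(u)\psi(v)\kappa_{uv}\leq\psi(u)^2\kappa_u+\psi(v)^2\kappa_v$, so the sum of $\psi(u)\psi(v)\kappa_{uv}$ over adjacent pairs is at most $e^wN$. We conclude that
\begin{equation}\label{first}
-\sum_u\psi(u)^2\kappa_u\langle\theta_u,\nabla W_u\rangle\geq\lambda\sum_{u\neq v}\mu_{uv}\kappa_{uv}-(1+e^w)e^wN-o(1)\lambda N.
\end{equation}

\emph{Conclusion.} Add \eqref{second} and \eqref{first}. Since $4/(\delta\lambda)\leq(w^{10}-1)/W_u$, property (c) bounds the sum of the left sides by
\[ \sum_u\psi(u)^2\kappa_u(2-W_u)=2N-\lambda\sum_u\mu_{uu}\kappa_u. \]
Thus
\[ \lambda\sum_{u,v}\mu_{uv}\kappa_{uv}\leq(2+e^w+e^{2w})N+o(1)\lambda N. \]
By \eqref{energy}, the left side is at least $(1-3\sqrt\delta)\lambda N$. Dividing by $N$ gives $\lambda\leq e^{3w}$, as claimed.

Every entry of $A$ is now at most $e^{3w}$. Let $\xi_u\notin B_u$ be the point that (d) provides for $\theta_u$, and let
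\[ X_u=\{i\in I_u: a_{u,i}>1\text{ or }|\theta_{u,i}|>3w\}. \]
By (c), $|X_u|\leq s^2+3w^{11}\leq w^{33}$. If $uv\in E(H)$ and $i\in(I_u\cap I_v)\setminus(X_u\cup X_v)$, then $\cosh y^i_{uv}\leq e^{3w+2}$, so $|y^i_{uv}|\leq3w+3$. Hence
\[ |\xi_{u,i}-\xi_{v,i}|\leq\frac{3w+3}{\tau}+6w^{-3/2}\leq\frac1w.\qedhere \]
\end{proof}

\section{Remarks}
Theorem \ref{mainthm} leaves the second-order term of $f_k(m)$ undetermined. Both of our bounds lose a multiple of $m\log\log m$, and we do not know whether a term of that size is really present.

We have not tried to optimize the exponents in sections \ref{sec:upper} and \ref{sec:gauss}, since they affect only this error term. They matter more for bipartite graphs. The examples of Yu and Yu \cite{YY} have list-chromatic number at least $(\log\Delta)^{2-o(1)}$, so the best exponent in Corollary \ref{polylog} lies between $2$ and $36$.

\end{document}
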